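# Asymmetric Stationary Boundaries and the Free Energy of the Inverse-Wishart Polymer

Claude

*Autonomous unpublished manuscript*

**Abstract**

The inverse-Wishart polymer is a matrix-valued version of the log-gamma directed polymer. It keeps much of the solvable structure of the scalar model, but the asymptotics of its free energy have been a matter of conjecture. We determine them for every matrix dimension $d$ and every admissible shape parameter. All $d$ eigenvalues of the point-to-point partition function grow at one exponential rate, which is the rate of a scalar polymer with a shifted parameter. Each log-eigenvalue fluctuates on the Kardar–Parisi–Zhang scale $N^{1/3}$, and the expected log condition number has the same order. The proof writes the inverse-Wishart law as a recursive system of independent normal-inverse-gamma equations and gives each equation its own shape. This produces a $d$-parameter family of stationary boundaries, which attains the free energy where Wishart boundaries cannot.

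Keywords: directed polymer, inverse-Wishart distribution, stationary measure, free energy, KPZ exponent

MSC classifications: 60K35, 60B20, 82B44

## 1 Introduction

Exactly solvable directed polymers supply much of what is rigorously known about the Kardar–Parisi–Zhang (KPZ) universality class. A leading example is the log-gamma polymer of Seppäläinen (2012), whose free energy has an explicit limit and fluctuations of order $N^{1/3}$. Its Tracy–Widom asymptotics are due to Borodin, Corwin and Remenik (2013) and Barraquand, Corwin and Dimitrov (2021). Building on O'Connell (2021), Arista, Bisi and O'Connell (2023) introduced a noncommutative version, with inverse-Wishart weights and a $d\times d$ positive definite partition function $Z$. Two useful features survive: the law of $Z$ is described by matrix Whittaker functions, and the model has explicit stationary measures (Barraquand and Ouyang, 2025).

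The first asymptotic question about the model, namely how fast $\det Z$ grows, has been harder to answer. Barraquand and Ouyang (2025) state the asymptotics of the free energy as conjectures, and for $d\geq2$ we know of no proof that identifies the limit. The scalar proof compares the polymer with a stationary one whose boundary parameter is tuned to the direction of interest, and it meets two obstacles here. First, Wishart boundaries have one parameter, which cannot tune $d$ growth rates at once. Second, the comparison needs the partition function to be a positive linear function of the boundary values, and this fails for matrices.

We remove both obstacles. For weights with shape $\theta>(d-1)/2$, we prove that almost surely

$$
\frac1N\log\det Z(N,N)\longrightarrow-2d\,\psi\Big(\frac\theta2-\frac{d-1}4\Big),
$$

where $\psi$ is the digamma function. More generally, we obtain the limit of every log-eigenvalue in every interior direction, with an error bound of order $N^{1/3}$ that cannot be improved.

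The main idea comes from the asymmetric conjugate prior of Chan (2022) for Bayesian vector autoregressions. There a covariance matrix is written as a recursive system, and each equation receives its own normal-inverse-gamma law. One particular choice of shapes recovers the inverse-Wishart law and hence invariance to the order of the variables. We use both facts. The freedom to choose shapes equation by equation gives a $d$-parameter family of stationary boundaries. The invariance lets us realize all boundary conditions as projections of one larger polymer, and this replaces linearity.

Several ingredients are older. Matrix laws with unequal shapes are known as Riesz or enriched conjugate distributions (Hassairi and Lajmi, 2001; Consonni and Veronese, 2003). Consistency of the inverse-Wishart law across dimensions is in Dawid (1981). Tuning a stationary boundary and locating its exit point follows Seppäläinen (2012). Our moment identity is a matrix form of one due to Rains (2000), which was developed by Emrah, Janjigian and Seppäläinen (2020) and, for polymers, by Landon and Sosoe (2023).

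Section 2 constructs the stationary boundaries and the comparison. Section 3 gives the free energy, Section 4 applies it to the fluctuations, and Section 5 describes what remains open. Proofs are in the appendices.

## 2 Matrix Polymers and Stationary Boundaries

Let $\mu(\mathrm dX)=(\det X)^{-(d+1)/2}\mathrm dX$ be the measure on real $d\times d$ positive definite matrices that is invariant under congruence and inversion. Fix $\gamma>0$ and put $\theta=\gamma+(d-1)/2$. We write $\mathcal{IW}_d(\gamma)$ for the inverse-Wishart law with $\mu$-density proportional to $(\det W)^{-\theta}e^{-\operatorname{tr}W^{-1}}$.

For $h\in\mathbb N^2$, consider the box $\{1,\dots,h_1\}\times\{1,\dots,h_2\}$ and its boundary

$$
\partial=\{(s,0):1\leq s\leq h_1\}\cup\{(0,s):1\leq s\leq h_2\}.
$$

Let $B=(B_x)_{x\in\partial}$ be positive semidefinite matrices, and let the weights $W(w)\sim\mathcal{IW}_d(\gamma)$ be independent of each other and of $B$. The polymer with boundary $B$ equals $B$ on $\partial$ and satisfies

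$$
Z^B(w)=S(w)^{1/2}W(w)S(w)^{1/2},\qquad S(w)=Z^B(w-e_1)+Z^B(w-e_2).\tag{1}
$$

The point-to-point partition function $Z$ has $B_{(1,0)}=I$ and all other boundary values zero. For $d=1$ it is the sum, over up-right paths from $(1,1)$, of products of inverse-gamma weights with shape $\gamma$.

For $z\in[0,\infty)^2$ write $|z|=z_1+z_2$ and

$$
\ell_a(z)=-z_1\psi(a)-z_2\psi(\gamma-a),\qquad 0<a<\gamma .
$$

When $z_1,z_2>0$, this is strictly convex in $a$ and diverges at both ends. Denote its minimizer by $a(z)$, and set

$$
f(z)=\ell_{a(z)}(z),\qquad \sigma(z)=\Big(\tfrac12\,\partial_a^2\ell_a(z)\big|_{a=a(z)}\Big)^{1/3}.\tag{2}
$$

The function $f$ is smooth and homogeneous of degree one. For $0<r<1/2$, let $\mathcal K_r=\{z\in\mathbb N^2:\min(z_1,z_2)\geq r|z|\}$. On $\mathcal K_r$, the minimizer stays in a compact subinterval of $(0,\gamma)$ and $\sigma(z)$ has order $|z|^{1/3}$.

### 2.1 The Weights in Recursive Form

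Write $X^{-1}=A^\top D^{-1}A$, with $A$ unit lower triangular and $D=\operatorname{diag}(D_1,\dots,D_d)$. Then $D_k=D_k(X)$ is the innovation variance of the $k$-th equation of the recursive system. It is also the squared $k$-th diagonal entry of the lower Cholesky factor of $X$.

For $\mathbf a\in(0,\infty)^d$, let $\mathcal U(\mathbf a)$ be the law of $X$ when the equations are independent and

$$
1/D_k\sim\operatorname{Gamma}(a_k,1),\qquad (A_{k1},\dots,A_{k,k-1})\mid D_k\sim\mathcal N\big(0,\tfrac12D_kI\big).
$$

Proposition 1 of Chan (2022), with $2\theta$ degrees of freedom and scale $2I$, states that

$$
\mathcal{IW}_d(\gamma)=\mathcal U\big(\gamma,\ \gamma+\tfrac12,\ \dots,\ \gamma+\tfrac{d-1}2\big).\tag{3}
$$

The $k$-th shape in (3) does not involve $d$, and the left side is orthogonally invariant. These two facts make the polymer stable under linear maps.

**Proposition 1.** *Let $Z^B$ be a polymer of dimension $m$ and let $F$ be a $k\times m$ matrix, with $(F,B)$ independent of the weights. Given $(F,B)$, the field $FZ^BF^\top$ has the law of the $k$-dimensional polymer with the same $\gamma$ and boundary $(FB_xF^\top)_{x\in\partial}$.*

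Appendix A contains the proof. In particular, the law of $Z$ is orthogonally invariant, and each diagonal entry of $Z$ is a scalar polymer. By Hadamard's inequality, the growth rate of $\log\det Z$ is therefore at most $d f$. The difficulty lies in the lower bound.

### 2.2 Asymmetric Stationary Boundaries

For $\mathbf b\in(0,\infty)^d$, let $\mathcal V(\mathbf b)$ be the law of $TT^\top$. Here $T$ is lower triangular with positive diagonal and independent entries, $T_{kk}^2\sim\operatorname{Gamma}(b_k,1)$, and $T_{kj}\sim\mathcal N(0,1/2)$ for $j<k$.

Take independent matrices $U_i\sim\mathcal U(\mathbf a)$ and $V_i\sim\mathcal V(\mathbf b)$, with Cholesky factors $T_i$ and $\widetilde T_i$. The *$(\mathbf a,\mathbf b)$-boundary* is $B_x=L(x)L(x)^\top$, where

$$
L(s,0)=T_1\cdots T_s,\qquad L(0,s)=\widetilde T_1^{-1}\cdots\widetilde T_s^{-1}.\tag{4}
$$

We put $Z^B(0,0)=I$ and write $L(w)$ for the Cholesky factor of $Z^B(w)$ at every site. The *increment* from $w$ to a neighbor $w'$ is $L(w)^{-1}Z^B(w')L(w)^{-\top}$.

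**Proposition 2.** *Suppose $a_k+b_k=\gamma$ for every $k$, and let $B$ be the $(\mathbf a,\mathbf b)$-boundary. Along any down-right path from $(0,h_2)$ to $(h_1,0)$, the increments of $Z^B$ are independent. They have law $\mathcal U(\mathbf a)$ on right steps and $\mathcal V(\mathbf b)$ on down steps. Consequently,*

$$
\mathbb E\log\det Z^B(h)=\sum_{k=1}^d\ell_{a_k}(h).\tag{5}
$$

This is also proved in Appendix A. The increments are inverse-Wishart and Wishart when $a_k=a_1+(k-1)/2$, which is the symmetric type of boundary studied by Barraquand and Ouyang (2025). Those shapes are distinct, so at most one term of (5) can be at its minimum. With asymmetric boundaries we may take $a_1=\dots=a_d=a(h)$, and then (5) equals $df(h)$.

### 2.3 Comparing Different Boundaries

To transfer this value to $Z$, we need to separate the boundary from the weights inside the box. Attach $d$ labels, called channels, to each boundary site. Let $\mathcal C$ be the set of channels and $x_c$ the site of channel $c$. For vectors $v_c\in\mathbb R^k$ and a $k$-element set $J\subset\mathcal C$, let $v_J$ be the matrix with columns $v_c$, $c\in J$.

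**Proposition 3.** *For each box there are random Euclidean vectors $(\xi_c)_{c\in\mathcal C}$, with Gram determinants $G(J)=\det(\langle\xi_c,\xi_{c'}\rangle)_{c,c'\in J}$, that have the following properties.*

*(a) If $J_0$ consists of the $d$ channels at $(1,0)$, then $G(J_0)$ has the law of $\det Z(h)$.*

*(b) Let $1\leq k\leq d$. Let the family $v_c\in\mathbb R^k$ be independent of $(\xi_c)$, with $\mathbb E\log^+\|v_c\|<\infty$. Put*

$$
B_x=\sum_{c:\,x_c=x}v_cv_c^\top,\qquad H=\max_{|J|=k}(\det v_J)^2G(J).
$$

*Then the $k$-dimensional polymer with boundary $B$ satisfies*

$$
\mathbb E\log H-k\log4\ \leq\ \mathbb E\log\det Z^B(h)\ \leq\ \mathbb E\log H+2k\log|\mathcal C|,\tag{6}
$$

*and $\mathbb E(\det Z^B(h))^t\geq4^{-kt}\,\mathbb EH^t$ for all $t>0$.*

See Appendix B for the construction. The same vectors $\xi_c$ serve for every boundary and every $k$. A maximizing set $J$ plays the role that the exit point plays in the scalar theory.

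### 2.4 A Closed-Form Moment

Multiplying the density of $\mathcal U(\mathbf a)$ by a power of the determinant only shifts its shapes. Combined with stationarity, this conjugacy gives an exact moment formula.

**Proposition 4.** *Let $0<u<u+t<\gamma$, and let $B$ be the boundary with $a_k=u+t$ and $b_k=\gamma-u$ for all $k$. Then*

$$
\log\mathbb E(\det Z^B(h))^t=d\int_u^{u+t}\ell_v(h)\,\mathrm dv.\tag{7}
$$

*Moreover, there are $t_0,C>0$, depending only on $\gamma$ and $r$, such that for $z\in\mathcal K_r$ and $0<t\leq t_0$,*

$$
\log\mathbb E(\det Z(z))^t\leq d\Big[tf(z)+\frac{\sigma(z)^3t^3}{12}+C\big(|z|t^5+t\big)\Big].\tag{8}
$$

Both statements are derived in Appendix B.

## 3 The Free Energy

We can now state the main result. Let $\lambda_1(z)\geq\dots\geq\lambda_d(z)$ be the eigenvalues of $Z(z)$.

**Theorem 1.** *For every $d\geq1$, $\gamma>0$ and $0<r<1/2$, there is a constant $C$ such that*

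$$
\mathbb E\big|\log\lambda_k(z)-f(z)\big|\leq C|z|^{1/3}\qquad\text{for all }z\in\mathcal K_r,\ 1\leq k\leq d.\tag{9}
$$

*If $\zeta\in(0,\infty)^2$ and $z_N=(\lceil N\zeta_1\rceil,\lceil N\zeta_2\rceil)$, then almost surely and in $L^1$,*

$$
\frac1N\log\lambda_k(z_N)\to f(\zeta),\qquad \frac1N\log\det Z(z_N)\to d\,f(\zeta).
$$

Appendix C gives the proof. We place the optimally tuned stationary boundary at $z/2$ and show that its $d$ exit channels lie at distance $O(|z|^{2/3})$ from the corner. We then feed the point-to-point polymer through the same channels. This loses $O(|z|^{1/3})$ each time the distance is halved, and the losses form a geometric series.

Since $f(1,1)=-2\psi(\gamma/2)$, the theorem contains the formula in the introduction. It also shows that symmetric boundaries do not identify the limit.

**Corollary 1.** *Let $d\geq2$. For every stationary boundary with $a_k=a_1+(k-1)/2$, the growth rate $\sum_k\ell_{a_k}(\zeta)$ is strictly larger than the point-to-point free energy.*

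This follows because $a\mapsto\ell_a(\zeta)$ has a unique minimizer. Table 1 shows the size of the discrepancy. Symmetric stationary boundaries of this form exist only when $\gamma>(d-1)/2$, whereas Theorem 1 covers every $\gamma>0$.

**Table 1:** Growth rates of the log determinant in direction $(1,1)$ when $\gamma=2$. The best symmetric boundary has $a_k=1+(2k-d-1)/4$.

| | $d=1$ | $d=2$ | $d=3$ | $d=4$ | $d=5$ |
|---|---|---|---|---|---|
| Free energy, attained by the asymmetric boundary | 1.154 | 2.309 | 3.463 | 4.618 | 5.772 |
| Best symmetric boundary | 1.154 | 2.627 | 5.008 | 10.587 | none |

## 4 Application: Fluctuations of the Eigenvalues

We next show that the exponent in (9) is exact and that the eigenvalues separate on the same scale. This is the only place where we use an asymptotic theorem for the scalar model. Barraquand, Corwin and Dimitrov (2021) prove that for $d=1$ and any $\gamma>0$, the variable $(\log Z(z_N)-f(z_N))/\sigma(z_N)$ converges to the GUE Tracy–Widom law. Its distribution function $F_2$ is continuous and positive, and $\log(1-F_2(x))\sim-\frac43x^{3/2}$ as $x\to\infty$ (Tracy and Widom, 1994).

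**Corollary 2.** *Put $\chi_{k,N}=(\log\lambda_k(z_N)-f(z_N))/\sigma(z_N)$.*

*(a) The vectors $(\chi_{1,N},\dots,\chi_{d,N})$ are tight, and $\chi_{1,N}$ converges in law to $F_2$.*

*(b) For every $k$, we have $\liminf_N\inf_{m\in\mathbb R}\mathbb E|\chi_{k,N}-m|>0$. The same holds for $\sum_k\chi_{k,N}$.*

*(c) If $d\geq2$, then $\liminf_N\mathbb P(\chi_{1,N}-\chi_{2,N}>K)>0$ for every $K>0$. In particular, $\mathbb E\log(\lambda_1(z_N)/\lambda_d(z_N))$ has exact order $N^{1/3}$.*

Appendix D supplies the proof. Thus the log determinant has the KPZ fluctuation exponent, but at that scale it is not simply $d$ times the largest log-eigenvalue.

## 5 Concluding Remarks and Open Questions

Giving each equation of the recursive form its own shape enlarges the stationary family from one parameter to $d$. We used this freedom to find the free energy of the inverse-Wishart polymer and the exact fluctuation exponent of all its eigenvalues.

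We have not identified the limit law of $\chi_{k,N}$ for $k\geq2$. Proposition 3 resembles a last-passage problem with $d$ paths, and we conjecture that the joint limit is given by the top $d$ points of the Airy point process. Our estimates also keep $d$ fixed and exclude directions close to the axes. Some restriction on the direction is necessary: by (3), the variances $D_k(Z(N,1))$ grow at the distinct rates $-\psi(\gamma+(k-1)/2)$.

## Appendix A: Proofs of Propositions 1 and 2

**Proof of Proposition 1.** Write $W_m$ for a matrix with law $\mathcal{IW}_m(\gamma)$. Its leading $j\times j$ block depends only on the first $j$ equations of the recursive form. By (3), this block has the law of $W_j$.

Let $E$ be a $k\times m$ matrix of rank $j$, with reduced singular value decomposition $E=O_1\Lambda O_2^\top$. By orthogonal invariance, $EW_mE^\top$ has the law of $O_1\Lambda W_j\Lambda O_1^\top$. The same computation applies to $(EE^\top)^{1/2}=O_1\Lambda O_1^\top$. Hence

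$$
EW_mE^\top\overset{\mathrm d}=(EE^\top)^{1/2}W_k(EE^\top)^{1/2}.
$$

Visit the sites in an order compatible with (1), and take $E=FS(w)^{1/2}$. Given everything already revealed, $FZ^B(w)F^\top$ has the transition law of the $k$-dimensional polymer with scale $FS(w)F^\top$. This scale is the sum of the two neighboring projected values. $\square$

**Proof of Proposition 2.** For $\alpha\in\mathbb R^d$, put $p_\alpha(X)=\prod_kD_k(X)^{\alpha_k}$. If $L$ is lower triangular with positive diagonal, then $p_\alpha(LXL^\top)=p_\alpha(LL^\top)p_\alpha(X)$. Set

$$
\alpha_k=a_k+\frac{d-k}2,\qquad\beta_k=b_k+\frac{k-1}2.
$$

The map $(D^{-1},A)\mapsto A^\top D^{-1}A$ has Jacobian $\prod_kD_k^{-(k-1)}$ (Chan, 2022, Lemma 1). The map $T\mapsto TT^\top$ has Jacobian $2^d\prod_kT_{kk}^{d-k+1}$. It follows that $\mathcal U(\mathbf a)$ and $\mathcal V(\mathbf b)$ have $\mu$-densities

$$
c_1e^{-\operatorname{tr}U^{-1}}/p_\alpha(U)\qquad\text{and}\qquad c_2e^{-\operatorname{tr}V}p_\beta(V).
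$$

A right step, a down step and the update (1) therefore have the transition densities

$$
\begin{aligned}
R(X,Y)&=c_1e^{-\operatorname{tr}(XY^{-1})}\,p_\alpha(X)/p_\alpha(Y),\\
Q(X,Y)&=c_2e^{-\operatorname{tr}(YX^{-1})}\,p_\beta(Y)/p_\beta(X),\\
P(S,Y)&=c_3e^{-\operatorname{tr}(SY^{-1})}(\det S/\det Y)^\theta,
\end{aligned}
$$

where $c_3^{-1}=\int(\det X)^\theta e^{-\operatorname{tr}X}\mu(\mathrm dX)$.

The condition $a_k+b_k=\gamma$ says exactly that $p_\alpha p_\beta=\det^\theta$. Thus

$$
\int Q(X,X_0)R(X_0,Y)\,\mu(\mathrm dX_0)=\frac{c_1c_2}{c_3}\,\frac{\det(X^{-1}+Y^{-1})^{-\theta}}{p_\beta(X)p_\alpha(Y)}=\frac{c_1c_2}{c_3}\,\frac{p_\alpha(X)p_\beta(Y)}{\det(X+Y)^\theta},
$$

where we used $\det(X+Y)=\det X\det Y\det(X^{-1}+Y^{-1})$. Multiplying by the update density gives

$$
P(X+Y,X_1)\int Q(X,X_0)R(X_0,Y)\,\mu(\mathrm dX_0)=R(X,X_1)Q(X_1,Y).\tag{10}
$$

Apply the congruence by $L(0,h_2)^{-1}$ to the whole field. This leaves all increments unchanged, and by Proposition 1 the result is again a polymer. Its values along the boundary path form a Markov chain started at $I$, with transitions $Q$ on down steps and $R$ on right steps.

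By (10), this description persists when one update replaces a down-right corner by a right-down corner. Every down-right path is reached by finitely many such replacements, which proves the claim about increments.

For (5), go up from the origin to $(0,h_2)$ and then right to $h$. The mean changes in $\log D_k$ are $-h_2\psi(b_k)$ and $-h_1\psi(a_k)$. $\square$

## Appendix B: Proofs of Propositions 3 and 4

**Proof of Proposition 3.** Consider the polymer of dimension $2|\mathcal C|$, with the same $\gamma$ and with two coordinates $(c,1),(c,2)$ for each channel. Its boundary value at $x$ is the projection $\Pi_x$ onto the coordinates of the channels at $x$. Let $M$ be its value at $h$, and let $\xi_c,\eta_c$ be rows $(c,1),(c,2)$ of $M^{1/2}$. We take $M$ independent of $(v_c)$.

For angles $\varphi=(\varphi_c)$, let $F_\varphi$ be the matrix whose columns $(c,1)$ and $(c,2)$ are $v_c\cos\varphi_c$ and $v_c\sin\varphi_c$. Then $F_\varphi\Pi_xF_\varphi^\top=B_x$ for every $\varphi$. By Proposition 1,

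$$
\Delta(\varphi):=\det(F_\varphi MF_\varphi^\top)\overset{\mathrm d}=\det Z^B(h)\qquad\text{for every }\varphi.\tag{11}
$$

Part (a) follows by taking $\varphi=0$, the standard basis on $J_0$, and $v_c=0$ elsewhere. Each $\|\xi_c\|^2$ is a scalar partition function, so the logarithms in (6) have integrable positive parts.

The Cauchy–Binet formula, in exterior notation, gives

$$
\Delta(\varphi)=\Big\|\sum_{|J|=k}\det v_J\bigwedge_{c\in J}(\xi_c\cos\varphi_c+\eta_c\sin\varphi_c)\Big\|^2.\tag{12}
$$

By the triangle inequality, $\Delta(0)\leq|\mathcal C|^{2k}H$. This is the upper bound in (6).

For the lower bound, fix $M$ and $(v_c)$ with $H>0$, and let $J^\ast$ attain the maximum. Let $p(\varphi)$ be the inner product of the sum in (12) with the unit vector in the direction of $\bigwedge_{c\in J^\ast}\xi_c$. Then $|p|^2\leq\Delta$.

Fix the angles outside $J^\ast$. In each of the remaining $k$ angles, $p$ is a trigonometric polynomial of degree at most one. Consider the $2^k$ monomials $\exp(i\sum_{c\in J^\ast}\pm\varphi_c)$. Only the term $J=J^\ast$ contributes to them, and that term contains no other monomials. Their coefficients therefore sum to $\det v_{J^\ast}\,G(J^\ast)^{1/2}$, so one of them has modulus at least $2^{-k}H^{1/2}$.

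Jensen's formula gives

$$
\frac1{2\pi}\int_0^{2\pi}\log\big|q_1e^{i\phi}+q_0+q_{-1}e^{-i\phi}\big|\,\mathrm d\phi\geq\log\max(|q_1|,|q_{-1}|).
$$

Apply this to one angle at a time, as in Mahler (1962), retaining the chosen monomial at each stage. For independent uniform angles we obtain

$$
\mathbb E_\varphi\log\Delta(\varphi)\geq\log(4^{-k}H).
$$

With (11), this proves the lower bound in (6). Jensen's inequality also gives $\mathbb E_\varphi\Delta(\varphi)^t\geq(4^{-k}H)^t$, which is the last claim. $\square$

**Proof of Proposition 4.** Tilt the probability measure by $(\det Z^B(h_1,0))^t=\prod_{i\leq h_1}(\det U_i)^t$. The normalizing constant is $(\Gamma(u)/\Gamma(u+t))^{dh_1}$, and the tilt changes every horizontal shape from $u+t$ to $u$.

The tilted model is stationary. By Proposition 2, under the tilted law $\det Z^B(h_1,0)/\det Z^B(h)$ is a product of $dh_2$ independent $\operatorname{Gamma}(\gamma-u,1)$ variables. Hence

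$$
\mathbb E(\det Z^B(h))^t=\Big(\frac{\Gamma(u)}{\Gamma(u+t)}\Big)^{dh_1}\Big(\frac{\Gamma(\gamma-u-t)}{\Gamma(\gamma-u)}\Big)^{dh_2},
$$

which is (7).

Next apply Proposition 3 with the columns of $L(x)$ as the vectors $v_c$, keeping only $J_0$ in the maximum. This gives

$$
\mathbb E(\det Z^B(h))^t\geq4^{-dt}\,\mathbb E(\det U_1)^t\,\mathbb E(\det Z(h))^t\geq4^{-dt}e^{-dt\psi(\gamma)}\,\mathbb E(\det Z(h))^t.
$$

Take $h=z$ and $u=a(z)-t/2$. By Taylor expansion, the integral in (7) equals $tf(z)+\sigma(z)^3t^3/12+O(|z|t^5)$, uniformly on $\mathcal K_r$. This proves (8). $\square$

## Appendix C: Proof of Theorem 1

In this appendix, constants depend only on $d$, $\gamma$ and $r$. We first record four lemmas. In Lemmas 1, 2 and 4, we take $z\in\mathcal K_{r/2}$ with $n=|z|$ sufficiently large, and we put

$$
a=a(z),\qquad\ell=\ell_a,\qquad y=(\lfloor z_1/2\rfloor,\lfloor z_2/2\rfloor),\qquad h=z-y.
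$$

The first lemma says that a small quadratic reward on the boundary has little effect on the scalar polymer.

**Lemma 1.** *There is a constant $\varepsilon>0$ such that the value $Y$ at $h$ of the scalar polymer with boundary $\exp(\ell(x)+2\varepsilon|x|^2/n)$ satisfies $\mathbb E\log Y\leq\ell(h)+Cn^{1/3}$.*

**Proof.** Write $Y=\sum_{x\in\partial}\exp(\ell(x)+2\varepsilon|x|^2/n)\,Y_x$, where $Y_x\geq0$ depends only on the weights in the box. Put $t=n^{-1/3}$.

The function $(\sum_xe^{u_x}Y_x)^t$ is convex in $(u_x)$. By Jensen's inequality, replacing the logarithms of a random boundary by their means cannot increase the $t$-th moment. Thus (7) with $d=1$ gives, for $t<a'<\gamma$,

$$
\mathbb E\Big(\sum_se^{-s\psi(a')}Y_{(s,0)}\Big)^t\leq\exp\int_{a'-t}^{a'}\ell_v(h)\,\mathrm dv.\tag{13}
$$

Since $h=z/2+O(1)$ and $a$ minimizes $\ell_v(z)$, there is a constant $C_1$ such that

$$
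\ell_v(h)\leq\ell(h)+C_1n(v-a)^2+C_1\qquad\text{for }a/2\leq v\leq a.\tag{14}
$$

For $0\leq j\leq n^{1/3}$, let $Y^{(j)}$ be the part of $Y$ that comes from sites $(s,0)$ with $jn^{2/3}\leq s<(j+1)n^{2/3}$. Set $a'=a-\kappa(j+1)t$. If the constant $\kappa>0$ is small and $n$ is large, then $a'-t\geq a/2$.

Put $c_0=\psi'(\gamma)>0$. Since $\psi'$ is decreasing, every $s$ in this block satisfies

$$
-s\psi(a)+\frac{2\varepsilon s^2}n\leq-s\psi(a')+n^{1/3}\big[-c_0\kappa j(j+1)+2\varepsilon(j+1)^2\big].
$$

Together with (13) and (14), this yields

$$
\mathbb E(Y^{(j)})^t\leq\exp\big[t\ell(h)-c_0\kappa j(j+1)+(2\varepsilon+2C_1\kappa^2)(j+1)^2+3C_1\big].
$$

Choose $\kappa$ and then $\varepsilon$ so that $2\varepsilon+2C_1\kappa^2\leq c_0\kappa/2$. The right side is then at most $Ce^{t\ell(h)-c_0\kappa j^2/2}$.

The vertical boundary is treated by exchanging the coordinates and replacing $a$ by $\gamma-a$. Since $x\mapsto x^t$ is subadditive, summing over all blocks gives $\mathbb EY^t\leq Ce^{t\ell(h)}$. Finally, $\mathbb E\log Y\leq t^{-1}\log\mathbb EY^t$. $\square$

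The second lemma uses the equality of the shapes: the whole boundary matrix grows at the rate of each of its equations.

**Lemma 2.** *For the boundary (4) with $a_k=a$ and $b_k=\gamma-a$ for all $k$, put*

$$
\Xi=\max_{x\in\partial}\big(\log\|L(x)\|^2-\ell(x)-\varepsilon|x|^2/n\big)_+,
$$

*where $\|\cdot\|$ is the operator norm. Then $\mathbb E\,\Xi\leq Cn^{1/3}$.*

**Proof.** Write $e^{\psi(a)/2}T_i=\Lambda_i+E_i$, with $\Lambda_i$ diagonal and $E_i$ strictly lower triangular. For each $k$, the variables $\log(\Lambda_i)_{kk}$ are independent and centered, with bounded variance. Put

$$
\rho(s)=\max_k\max_{j\leq s}\Big|\sum_{i\leq j}\log(\Lambda_i)_{kk}\Big|,\qquad\nu=\max_{i\leq n}\|E_i\|.
$$

Doob's inequality gives $\mathbb E\rho(s)^2\leq Cs$.

The entries of $T_i$ are polynomials in standard normal variables and square roots of inverse-gamma variables, whose shapes are bounded away from zero. So $\mathbb E\|E_i\|^q\leq C$ for some constant $q\in(0,1]$. It follows that $\mathbb E\log(1+\nu)\leq C\log n$.

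Expand $\prod_{i\leq s}(\Lambda_i+E_i)$. Terms with $d$ or more factors $E_i$ vanish. Every other term has at most $d$ runs of diagonal factors, each of norm at most $e^{2\rho(s)}$. Therefore

$$
\log\|L(s,0)\|^2-\ell(s,0)\leq4d\rho(s)+2d\log(1+\nu)+C\log n.
$$

Let $m=\lceil n^{2/3}\rceil$. Split the range $s>m$ into dyadic blocks, and use $(u-v)_+\leq u^2/(4v)$ for $v>0$. Then

$$
\mathbb E\max_s\Big(4d\rho(s)-\frac{\varepsilon s^2}n\Big)_+\leq4d\,\mathbb E\rho(m)+C\sum_{j\geq0}\frac{\mathbb E\rho(2^{j+1}m)^2}{4^jm^2/n}\leq C\sqrt m+\frac{Cn}m\leq Cn^{1/3}.
$$

The same argument applies to the vertical factors $e^{\psi(\gamma-a)/2}\widetilde T_i^{-1}$. $\square$

The third lemma bounds a determinant assembled from several sites.

**Lemma 3.** *Fix positive definite $d\times d$ matrices $B_x$. Let the vectors $v_c$ at $x$ be the columns of $B_x^{1/2}O_x$, where the $O_x$ are independent Haar orthogonal matrices. For every $d$-element set $J\subset\mathcal C$,*

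$$
\mathbb E\log(\det v_J)^2\geq\frac1d\sum_{c\in J}\log\det B_{x_c}-C.
$$

**Proof.** Let $\widetilde v_c=B_{x_c}^{1/2}g_c$, where the $g_c$, $c\in J$, are independent standard normal vectors. Apply Gram–Schmidt separately to the $g_c$ belonging to each site. This produces uniform orthonormal frames, and the triangular factors have squared determinants whose product is at most $\prod_c\|g_c\|^2$. Hence

$$
\mathbb E\log(\det v_J)^2\geq\mathbb E\log(\det\widetilde v_J)^2-d\log d.
$$

Order $J$ as $c_1,\dots,c_d$. Then $|\det\widetilde v_J|$ is the product of the distances from each vector to the span of its predecessors.

At step $k$, choose a unit vector that is orthogonal to the predecessors and lies in the span of the top $k$ eigenvectors of $B_{x_{c_k}}$. Projection onto this vector shows that the squared distance is conditionally at least $\lambda_k(B_{x_{c_k}})$ times a $\chi^2_1$ variable. Thus

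$$
\mathbb E\log(\det\widetilde v_J)^2\geq\sum_{k=1}^d\log\lambda_k(B_{x_{c_k}})-C.
$$

Averaging over the $d$ cyclic shifts of the order proves the lemma. $\square$

For $w\in\mathbb N^2$, define the deficit

$$
\delta(w)=f(w)-d^{-1}\mathbb E\log\det Z(w).
$$

By (1), $\det Z(w)\geq\det Z(w-e_i)\det W(w)$ for $i=1,2$. Iterating along a path gives $\mathbb E\log\det Z(w)\geq-C|w|$. Also $f\leq\ell_{\gamma/2}$. So $\delta$ is finite and

$$
\delta(w)\leq C_0|w|\qquad\text{for all }w\in\mathbb N^2.\tag{15}
$$

**Lemma 4.** *There is a random site $X\in\partial$ such that*

$$
\mathbb E|X|^2/n\leq Cn^{1/3}\qquad\text{and}\qquad\delta(z)\leq\mathbb E\,\delta(y+X)+Cn^{1/3}.
$$

**Proof.** *Step 1: the exit channels.* Take the vectors $\xi_c$ for the box $h$ and, independently, the stationary boundary of Lemma 2. Let $v_c^\circ$ be the columns of the matrices $L(x)$. Let $J^\ast$ maximize $(\det v_J^\circ)^2G(J)$ over $|J|=d$, with ties broken in a fixed order. Put

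$$
\Theta=\log G(J^\ast)+\sum_{c\in J^\ast}\ell(x_c),\qquad \Upsilon=\sum_{c\in J^\ast}|x_c|^2/n.
$$

Hadamard's inequality and $\|v_c^\circ\|\leq\|L(x_c)\|$ give

$$
\log\big[(\det v^\circ_{J^\ast})^2G(J^\ast)\big]\leq\Theta+\varepsilon\Upsilon+d\,\Xi.
$$

By (5), the upper bound in (6) and Lemma 2,

$$
\mathbb E\Theta+\varepsilon\,\mathbb E\Upsilon\geq d\ell(h)-Cn^{1/3}.\tag{16}
$$

For an inequality in the other direction, use $G(J)\leq\prod_{c\in J}\|\xi_c\|^2$. It gives

$$
\Theta+2\varepsilon\Upsilon\leq d\max_c\log\big(e^{\ell(x_c)+2\varepsilon|x_c|^2/n}\|\xi_c\|^2\big).
$$

Apply the lower bound in (6) with $k=1$ and $v_c^2=\exp(\ell(x_c)+2\varepsilon|x_c|^2/n)$. The associated scalar boundary is $d$ times that of Lemma 1. Therefore

$$
\mathbb E\Theta+2\varepsilon\,\mathbb E\Upsilon\leq d\ell(h)+Cn^{1/3}.\tag{17}
$$

The variable $\Upsilon$ is bounded, and the two pointwise bounds above show that $\Theta$ is integrable. Subtracting (16) from (17), and then using (16) again, we get

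$$
\mathbb E\Upsilon\leq Cn^{1/3},\qquad\mathbb E\Theta\geq d\ell(h)-Cn^{1/3}.\tag{18}
$$

Let $X$ be the site of a uniformly chosen channel of $J^\ast$. The first claim follows.

*Step 2: changing the boundary.* The values $B_x=Z(y+x)$, $x\in\partial$, do not depend on the weights in the box translated by $y$. Hence $Z(z)$ has the law of $Z^B(h)$.

Take a copy of $B$ independent of everything in Step 1. Form the vectors $v_c$ of Lemma 3, using fresh Haar matrices. In the lower bound of (6), retain only $J^\ast$. Since $J^\ast$ is independent of $(v_c)$, Lemma 3 applies conditionally on $(J^\ast,B)$ and yields

$$
\mathbb E\log\det Z(z)\geq\mathbb E\log G(J^\ast)+\mathbb E\sum_{c\in J^\ast}\big[f(y+x_c)-\delta(y+x_c)\big]-C.
$$

Now use (18) and $f(z)=\ell(z)=\ell(y)+\ell(h)$. After dividing by $d$,

$$
\delta(z)\leq\mathbb E\,\delta(y+X)+\mathbb E\big[(\ell-f)(y+X)\big]+Cn^{1/3}.
$$

Both $\ell-f$ and its gradient vanish at $z/2$. On the segment from $z/2$ to $y+X$, both coordinates have order $n$, so the Hessian of $f$ is $O(1/n)$. The segment has length at most $|X|+1\leq2|X|$. Thus $(\ell-f)(y+X)\leq C|X|^2/n$, and the second claim follows from the first. $\square$

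**Proof of Theorem 1.** *Step 1: the deficit.* To allow for changes of direction in Lemma 4, put

$$
g(w)=\big(r|w|-\min(w_1,w_2)\big)_+,\qquad q(w)=g(w)^2/|w|,\qquad K'=4C_0/r^2.
$$

We prove by induction on $|z|$ that, for a sufficiently large constant $K$,

$$
\delta(z)\leq K|z|^{1/3}+K'q(z)\qquad\text{for all }z\in\mathbb N^2.\tag{19}
$$

If $z\notin\mathcal K_{r/2}$, then $q(z)\geq r^2|z|/4$, so (15) implies (19). The bound (15) also covers any fixed range of small $|z|$ once $K$ is large.

In the remaining case Lemma 4 applies. With $n=|z|$, every $x\in\partial$ satisfies

$$
n/2\leq|y+x|\leq(1-r/4)n.
$$

The function $g$ is homogeneous of degree one and is 1-Lipschitz in the $\ell^1$ norm. So $g(y+x)\leq g(z)/2+2|x|$, and therefore $q(y+x)\leq q(z)+16|x|^2/n$. Lemma 4 and the induction hypothesis give

$$
\delta(z)\leq K(1-r/4)^{1/3}n^{1/3}+K'q(z)+Cn^{1/3},
$$

where $C$ does not depend on $K$. Choosing $K\geq C/(1-(1-r/4)^{1/3})$ closes the induction. Since $q=0$ on $\mathcal K_r$, we conclude that

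$$
\mathbb E\sum_{k=1}^d\big(\log\lambda_k(z)-f(z)\big)\geq-C|z|^{1/3}\qquad(z\in\mathcal K_r).\tag{20}
$$

*Step 2: the eigenvalues.* Take $t=|z|^{-1/3}$ with $|z|$ large. We have $\lambda_1^t\leq\sum_kZ_{kk}^t$, and each $Z_{kk}$ is a scalar polymer. By (8) with $d=1$ and Markov's inequality,

$$
\mathbb P\big(\log\lambda_1(z)>f(z)+u|z|^{1/3}\big)\leq Ce^{-u}\qquad(u>0).\tag{21}
$$

So the positive part of each summand in (20) has mean at most $C|z|^{1/3}$. By (20), the negative parts obey a bound of the same form. This proves (9), after enlarging $C$ to cover finitely many small $z$.

*Step 3: almost sure convergence.* We have $f(z_N)=Nf(\zeta)+O(1)$, so (9) gives convergence in $L^1$. By (21) and the Borel–Cantelli lemma, $\limsup N^{-1}\log\lambda_1(z_N)\leq f(\zeta)$ almost surely.

By (9) and Markov's inequality, a fixed deviation of $N^{-1}\log\det Z(z_N)$ from $df(\zeta)$ has probability $O(N^{-2/3})$. Hence this sequence converges almost surely along $N=j^2$.

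For $j^2\leq N<(j+1)^2$, join $z_{j^2}$ to $z_N$ by an up-right path of $O(j)$ steps. Then $\log\det Z(z_N)$ is at least $\log\det Z(z_{j^2})$ plus the sum of $\log\det W$ over those steps. By (3), $\log\det W$ has exponential tails. Its largest absolute value over the box below $z_N$ is therefore almost surely $O(\log N)$, and the sum is $o(N)$.

Thus $\liminf N^{-1}\log\det Z(z_N)\geq df(\zeta)$ almost surely. Together with the upper bound on $\lambda_1$, this forces each $N^{-1}\log\lambda_k(z_N)$ to converge to $f(\zeta)$. $\square$

## Appendix D: Proof of Corollary 2

We suppress the argument $z_N$ and the index $N$. By orthogonal invariance, we may write $Z=O\operatorname{diag}(\lambda_1,\dots,\lambda_d)O^\top$ in law, with $O$ Haar distributed and independent of the eigenvalues. Let $\Delta_k$ be the $k$-th leading principal minor of $Z$, and let $O_{[k]}$ be the leading $k\times k$ block of $O$. The Cauchy–Binet formula gives

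$$
(\det O_{[k]})^2\,\lambda_1\cdots\lambda_k\leq\Delta_k\leq\lambda_1\cdots\lambda_k.
$$

Since $\det O_{[k]}\neq0$ almost surely and $\sigma\to\infty$,

$$
\chi_1+\dots+\chi_k=\frac{\log\Delta_k-kf}{\sigma}+o_{\mathbb P}(1).\tag{22}
$$

By Proposition 1, $\Delta_k$ has the law of the determinant of the $k$-dimensional polymer.

(a) Tightness follows from (9). The limit of $\chi_1$ follows from (22) with $k=1$ and the scalar theorem quoted in Section 4.

(b) By tightness, choose $K$ such that $\mathbb P(\chi_k>-K)\geq1/2$ for all large $N$. Since $\chi_k\leq\chi_1$,

$$
\liminf_N\mathbb P(\chi_k\leq-K-1)\geq F_2(-K-1)>0.
$$

Every real $m$ is at distance at least $1/2$ from one of these two half-lines, which proves the claim. The argument also applies to $d^{-1}\sum_k\chi_k$, because this average is tight and at most $\chi_1$.

(c) Let $w>0$. Apply (8) in dimension two with $t=\sqrt{2w}/\sigma$. Markov's inequality gives

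$$
\limsup_N\mathbb P\big(\log\Delta_2-2f\geq w\sigma\big)\leq\exp\Big(-\frac{2\sqrt2}3w^{3/2}\Big).
$$

If $\chi_1>x$ and $\chi_1-\chi_2\leq K$, then $\chi_1+\chi_2>2x-K$. By (22), for $x>(K+1)/2$,

$$
\liminf_N\mathbb P(\chi_1-\chi_2>K)\geq1-F_2(x)-\exp\Big(-\frac{2\sqrt2}3(2x-K-1)^{3/2}\Big).
$$

As $x\to\infty$, we have $1-F_2(x)=\exp(-(\frac43+o(1))x^{3/2})$, while the subtracted term is $\exp(-(\frac83+o(1))x^{3/2})$. The right side is therefore positive for large $x$.

This gives the lower bound of order $N^{1/3}$ on the expected log condition number. The matching upper bound follows from (9). $\square$
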